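# Split-merge transformations have a unique invariant distribution for every splitting law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Markov chain on partitions of $[0,1]$ in which two parts are drawn by size-biased sampling. Distinct parts merge with probability $\beta_m$. A part drawn twice splits with probability $\beta_s$, in a proportion with law $\sigma$. We prove that this chain has exactly one invariant distribution for every choice of $\sigma,\beta_m,\beta_s$, and we determine when it converges to that distribution from every initial state. In particular, for uniform splitting the Poisson–Dirichlet law with parameter $\theta=\beta_s/\beta_m$ is the only invariant distribution for all $\theta>0$. This was known for $\theta\le1$. The proof rests on a gradient bound for the resolvent, and requires neither reversibility nor any regularity of $\sigma$.

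## 1 Introduction

The ranked partitions of the unit interval form the space
$$\Omega_1=\{p=(p_i)_{i\ge1}:\ p_1\ge p_2\ge\dots\ge0,\ |p|_1=1\},$$
which we give the $\ell^1$ metric. Fix $\beta_m,\beta_s\in(0,1]$ and a probability measure $\sigma$ on $(0,1/2]$. Throughout, $U$ denotes a random variable with law $\sigma$.

Mayer-Wolf, Zeitouni and Zerner [10] introduced the following *coagulation-fragmentation* chain $(\xi(n))_{n\ge0}$ on $\Omega_1$. In state $p$, draw indices $i,j$ independently with law $p$.

- If $i\ne j$, then with probability $\beta_m$ replace $p_i$ and $p_j$ by their sum. Call the ranked result $M_{ij}p$.
- If $i=j$, then with probability $\beta_s$ replace $p_i$ by $Up_i$ and $(1-U)p_i$, using a fresh copy of $U$. Call the ranked result $S_i^Up$.

In the remaining cases the chain stays at $p$. With $\theta=\beta_s/\beta_m$, the transition operator is $K=I+\beta_mL$, where
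$$L\varphi(p)=\sum_{i\ne j}p_ip_j\,[\varphi(M_{ij}p)-\varphi(p)]+\theta\sum_ip_i^2\,E[\varphi(S_i^Up)-\varphi(p)].\tag{1.1}$$
We write $(p(t))_{t\ge0}$ for the continuous-time process with semigroup $P_t=e^{tL}$. It has the same invariant distributions as $K$.

Suppose that $\sigma$ is uniform. Then the Poisson–Dirichlet law $PD(\theta)$ is invariant [10, Theorem 3(a)]. For $\beta_m=\beta_s=1$, Diaconis, Mayer-Wolf, Zeitouni and Zerner [4] proved Vershik's conjecture that no other distribution is invariant. They left other values of $\theta$ open. We prove uniqueness for the whole family of chains.

**Theorem 1.1.** *Let $\sigma$, $\beta_m$ and $\beta_s$ be arbitrary.*

*(a) $K$ has exactly one invariant probability measure $\pi$ on $\Omega_1$.*

*(b) For every probability measure $\mu$ on $\Omega_1$, both $\mu P_t$ and $\frac1n\sum_{k<n}\mu K^k$ converge weakly to $\pi$.*

*(c) $\mu K^n$ converges weakly to $\pi$ for every $\mu$ if and only if*
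$$\min(\beta_m,\beta_s)<1\qquad\text{or}\qquad\int x^{-1}\sigma(dx)=\infty.\tag{1.2}$$

**Corollary 1.2.** *Let $\sigma$ be uniform. For every $\theta>0$, $PD(\theta)$ is the unique invariant distribution, and $\xi(n)$ converges in law to it from every initial state.*

The difficulty comes from the small parts. A part of size $y$ is left alone for a time of order $1/y$, and an invariant measure may have infinitely many parts. Moreover, if $\sigma$ is singular, one cannot expect to couple two splits so that they produce equal pieces. We instead bound the gradient of the resolvent $\lambda(\lambda-L)^{-1}f$, uniformly as $\lambda\to0$. There are three steps.

1. The mass in small parts is controlled uniformly in time, with exponentially small failure probability (Proposition 2.2).
2. The derivative with respect to a large part is estimated by following two marked points in a single copy of the process until they meet (Proposition 3.1 and Lemma 4.2).
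3. Until a small part is sampled, it only changes the speed at which the other parts evolve, and the resolvent is insensitive to this. The derivative with respect to a small part is thereby reduced to derivatives with respect to large parts, up to a small multiple of the quantity being estimated (Lemma 4.3).

These steps give the gradient bound, Theorem 4.1, from which Theorem 1.1 is deduced in Section 5.

The closest earlier results are as follows. For uniform $\sigma$, uniqueness under additional assumptions on the measure was proved in [10, 11, 14]. The proof in [4] for $\theta=1$ uses characters of the symmetric group. Schramm [13] found a second proof by coupling. His argument extends to $\theta\le1$, as noted in [6] and [2], and in that range it also gives convergence statements close to (b). For $\theta>1$, Chleboun, Gabriel and Grosskinsky [3] report that no proof is known even among reversible measures. They remark that such a proof would extend their limit theorems for condensing particle systems to all $\theta$, and Corollary 1.2 provides it. For general $\sigma$, the paper [10] proves existence. It also proves uniqueness when $\int x^{-1}\sigma(dx)<\infty$, in which case the one-part partition is positive recurrent. We know of no earlier uniqueness result for a non-uniform $\sigma$ for which this integral diverges.

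Several general ideas are borrowed. Deducing uniqueness from equicontinuity at an accessible point is a standard method; see [7, 8, 9]. Our gradient inequality is of Doeblin–Fortet type [5]. Step 1 plays the role of the a priori estimate in [4]. Its proof follows characteristics of the Burgers equation satisfied by the Laplace transform under multiplicative coagulation, a classical device (see [1, 12]).

We do not identify $\pi$ for non-uniform $\sigma$, and we give no rate of convergence. No rate can be uniform in the initial state: starting from $N$ equal parts, the largest part after $n$ steps is at most $(n+1)/N$.

## 2 Coagulation-fragmentation with a marked part

### 2.1 Preliminaries

Put $b=1+\theta$, which bounds the total jump rate in (1.1). Let $s=(1,0,0,\dots)$. Let $\Omega_f\subset\Omega_1$ be the dense set of partitions with finitely many positive parts; it is preserved by the dynamics.

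The maps $M_{ij}$ and $S_i^U$ are continuous, and the weights $(p_ip_j)_{i,j}$ are $\ell^1$-continuous in $p$. Hence $K$ preserves bounded continuous functions. The variable $p(t)$ has the law of $\xi(N)$, where $N$ is an independent Poisson variable of mean $t/\beta_m$. For $\lambda>0$ set
$$R_\lambda=\lambda(\lambda-L)^{-1}=\lambda\int_0^\infty e^{-\lambda t}P_t\,dt=(1-\alpha)\sum_{n\ge0}\alpha^nK^n,\qquad\alpha=\frac1{1+\lambda\beta_m}.\tag{2.1}$$

A *marked partition* is a pair $(p,i)$ with $p_i>0$. The mark follows its part through mergers. When that part splits, the mark moves to the piece $Up_i$ with probability $U$, and to the other piece otherwise. Denote the resulting generator by $\tilde L$, and put $\tilde K=I+\beta_m\tilde L$. Every move takes a size-biased mark to a size-biased mark. Therefore, for bounded $\varphi$,
$$L\Big(q\mapsto\sum_iq_i\varphi(q,i)\Big)(p)=\sum_ip_i\,\tilde L\varphi(p,i).\tag{2.2}$$
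This identity holds separately for the merging and the splitting terms.

We extend each function on $\Omega_1$ to finite vectors with positive entries, by normalizing and ranking the vector. The extension is symmetric and homogeneous of degree $0$. Call a bounded continuous function $\varphi$ on $\Omega_1$ *smooth* if its extension is $C^1$ on every $(0,\infty)^n$ and
$$\|\partial\varphi\|:=\sup\{|\partial_i\varphi(p)|:\ p\in\Omega_f,\ p_i>0\}<\infty.$$
Homogeneity gives
$$\partial_i\varphi(cp)=c^{-1}\partial_i\varphi(p),\qquad\sum_ip_i\,\partial_i\varphi(p)=0.\tag{2.3}$$
Integrating along segments and using the density of $\Omega_f$, we see that a smooth $\varphi$ is $\|\partial\varphi\|$-Lipschitz on $\Omega_1$.

Let $\mathcal A$ be the algebra generated by $1$ and the power sums $\sum_ip_i^k$, $k\ge2$. Its elements are smooth. The power sums are continuous and separate points on the set of ranked sequences with sum at most $1$, which is compact in the product topology. By the Stone–Weierstrass theorem, $\mathcal A$ determines probability measures on $\Omega_1$.

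**Lemma 2.1.** *If $\varphi$ is smooth, then so is $L\varphi$, and on $\Omega_f$*
$$\partial_iL\varphi(p)=\tilde L(\partial\varphi)(p,i)+h_\varphi(p,i),\qquad|h_\varphi|\le8b\|\varphi\|_\infty.\tag{2.4}$$
*Moreover $\|\partial K^n\varphi\|\le\|\partial\varphi\|+8bn\|\varphi\|_\infty$, and $R_\lambda\varphi$ is smooth.*

**Proof.** For an unnormalized vector $p$, the right side of (1.1) equals $|p|_1^2L\varphi(p)$. Differentiate in $p_i$ at $|p|_1=1$. The derivative of $\varphi(S_i^Up)$ is the average, with weights $U$ and $1-U$, of the derivatives with respect to the two pieces. Thus the terms in which $\varphi$ is differentiated add up to $\tilde L(\partial\varphi)(p,i)$. The remaining terms are
$$h_\varphi(p,i)=2\sum_{j\ne i}p_j[\varphi(M_{ij}p)-\varphi(p)]+2\theta p_iE[\varphi(S_i^Up)-\varphi(p)]-2L\varphi(p).$$
This proves (2.4). Since $\partial K\varphi=\tilde K\partial\varphi+\beta_mh_\varphi$, the bound for $K^n$ follows by induction. The series (2.1) can then be differentiated term by term. $\square$

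### 2.2 The mass in small parts

For $z>0$ define
$$F(p,z)=\sum_ip_ie^{-zp_i},\qquad\psi(z)=100b\Big(\frac1{1+z}+E\frac1{1+zU}\Big),$$
$$H(p,z)=\sup_{w\ge z}\,\big(F(p,w)-\psi(w)\big).$$
All three are continuous and nonincreasing in $z$, and tend to $0$ as $z\to\infty$. The function $z\psi(z)$ is nondecreasing. Also
$$\sum_{i:\,p_i\le1/z}p_i\le3F(p,z).\tag{2.5}$$

**Proposition 2.2.** *Let $p\in\Omega_1$ and $z,a>0$ satisfy $F(p,z)+\psi(z)+a\le\frac14$. For the chain started at $p$ and every $n\ge0$,*
$$P\big[F(\xi(n),z)-\psi(z)\ge H(p,z)+a\big]\le e^{-az}.\tag{2.6}$$
*If a mark starts in part $i$, and $X(n)$ is the size of the marked part at time $n$, then*
$$Ee^{-zX(n)}\le e^{-zp_i}+\psi(z)+e^{-az}.\tag{2.7}$$

The Appendix contains the proof. Neither bound depends on $n$, so both also hold in continuous time.

**Corollary 2.3.** *For every probability measure $\mu$ on $\Omega_1$, the families $(\mu K^n)_{n\ge0}$ and $(\mu P_t)_{t\ge0}$ are tight in $\Omega_1$.*

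**Proof.** Fix $p$, take $a=1/8$, and average (2.7) over a size-biased $i$. By (2.2), for all large $z$,
$$\sup_nE_pF(\xi(n),z)\le F(p,z)+\psi(z)+e^{-z/8}.$$
By dominated convergence, $\sup_nE_\mu F(\xi(n),z)\to0$ as $z\to\infty$. Since $p_j\le1/j$, (2.5) gives $\sum_{j>k}p_j\le3F(p,k)$. Subsets of $\Omega_1$ with uniformly small tails are relatively compact, so $(\mu K^n)$ is tight. Each $\mu P_t$ is a mixture of these measures. $\square$

We next define a weight. Let $\eta\in(0,1/24]$; its value will be chosen at the end of Section 4. Fix $z_0\ge4b/\eta^2$ with $\psi(z_0)\le\eta$, and put
$$Z(p)=\min\{z\ge z_0:\ H(p,z)+z^{-1/2}\le\eta\}<\infty.$$
In particular,
$$F(p,z)\le2\eta\qquad\text{for }z\ge Z(p).\tag{2.8}$$
From now on $C$ denotes an absolute constant, which may change from line to line. **It never depends on $\eta$**, nor on the parameters of the chain.

**Lemma 2.4.**

*(a) $E_p\,Z(p(t))^4\le CZ(p)^4$ for all $p\in\Omega_1$ and $t\ge0$.*

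*(b) Let $q\in\Omega_f$ and $0\le y\le1$. Obtain $q'$ by adding mass $y$ to one part of $q$, or by appending one or two parts of total mass $y$. Then $Z(q')\le4Z(q)$.*

*(c) Let $p\in\Omega_f$ and $0<p_i\le1/Z(p)$. If $q$ is obtained by deleting $p_i$ and normalizing, then $Z(q)\le4Z(p)$.*

*(d) If $p_1\ge1-\eta/4$, then $Z(p)=z_0$.*

**Proof.** (a) Let $z=Z(p)$, $a=z^{-1/2}/4$ and $\ell\ge4$. For $w\ge z$ we have $H(p,w)\le\eta-4a$ and $F(p,w)+\psi(w)+a\le3\eta$. Apply (2.6) at each $w\in\ell z+\{0,1,2,\dots\}$. Outside an event of probability at most
$$\sum_{k\ge0}e^{-a(\ell z+k)}\le(1+4\sqrt z)\,e^{-\ell\sqrt z/4}\le e^{-\ell}$$
(the last step uses $z\ge64$), we have $F(p(t),w)-\psi(w)\le\eta-3a$ for all these $w$.

Now $F$ is nonincreasing in $w$, and $\psi(w)-\psi(w+1)\le\psi(w)/w\le a$. Outside the same event, therefore,
$$H(p(t),\ell z)\le\eta-2a\le\eta-(\ell z)^{-1/2}.$$
Thus $P_p[Z(p(t))>\ell z]\le e^{-\ell}$ for all $\ell\ge4$, which gives (a).

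(b) Let $z=Z(q)$, $w\ge4z$ and $v=w/(1+y)\ge z$. At most two terms $xe^{-vx}$ are new, and each is at most $1/(ev)$. Therefore
$$F\Big(\frac{q'}{1+y},w\Big)\le\frac{F(q,v)+1/v}{1+y}\le\eta-z^{-1/2}+\psi(w)+\frac1w,$$
where we used $v\psi(v)\le w\psi(w)$. Finally, $1/w\le z^{-1/2}-(4z)^{-1/2}$.

(c) With $z=Z(p)$, we have $F(q,w)\le F(p,w)/(1-p_i)\le F(p,w)+2/z$. Again $2/z\le z^{-1/2}-(4z)^{-1/2}$.

(d) For $w\ge z_0$ we have $F(p,w)\le\eta/4+e^{-w/2}\le\eta/2$. Also $z_0^{-1/2}\le\eta/2$. $\square$

## 3 Coupling of two marks

Place two marks $I(t)$ and $J(t)$ on the same process $p(t)$. Each follows the rule of Section 2.1, and once they lie in the same part they move together. Then $(p(t),I(t))$ and $(p(t),J(t))$ both have generator $\tilde L$. Let $\tau$ be the first time at which the marks lie in the same part.

**Proposition 3.1.** *Let $p\in\Omega_1$, $z\ge Z(p)$ and $p_i\ge1/z$. Start from $p(0)=p$ and $I(0)=i$, with $J(0)$ size-biased. Then*
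$$P[\tau>z^2\eta^{-3}]\le21\eta.$$

**Proof.** Put $w=z/\eta$ and $T=w^2/\eta=z^2\eta^{-3}$. Let $X(t)$ and $X'(t)$ be the sizes of the parts carrying $I(t)$ and $J(t)$. By (2.8), we may apply (2.7) at $w$ with $a=1/8$. Since $e^{-w/8}\le\eta$, for every $t$,
$$Ee^{-wX(t)}\le e^{-1/\eta}+2\eta\le3\eta,\qquad Ee^{-wX'(t)}\le F(p,w)+2\eta\le4\eta.$$
By Markov's inequality, $P[\min(X(t),X'(t))<1/w]\le7e\eta\le20\eta$.

Before time $\tau$ the two marked parts merge at rate $2X(t)X'(t)$, so
$$E\int_0^\tau2X(t)X'(t)\,dt\le1.$$
Hence the expected time before $\tau$ during which both parts have size at least $1/w$ is at most $w^2/2$. It follows that
$$T\,P[\tau>T]\le\int_0^TP[\tau>t]\,dt\le\frac{w^2}2+20\eta T\le21\eta T.\qquad\square$$

## 4 Equicontinuity of the resolvent

**Theorem 4.1.** *There are absolute constants $\eta\in(0,1/24]$ and $C_0$ with the following property. If $f$ is smooth, $\|f\|_\infty\le1$, $\|\partial f\|\le1$ and $0<\lambda\le1$, then*
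$$|\partial_iR_\lambda f(p)|\le C_0\,b\,Z(p)^2\qquad(p\in\Omega_f,\ p_i>0).\tag{4.1}$$
*Consequently, with $C_1=2C_0bz_0^2$,*
$$|R_\lambda f(p)-R_\lambda f(s)|\le C_1(1-p_1)\qquad(p\in\Omega_1,\ p_1\ge1-\eta/4).\tag{4.2}$$

Fix such $f$ and $\lambda$, and leave $\eta$ free for the moment. Write $u=R_\lambda f$ and $g(p,i)=\partial_iu(p)$. Then $|u|\le1$ and
$$Lu=\lambda(u-f).\tag{4.3}$$
Define
$$\Lambda=\sup_{p\in\Omega_f,\ p_i>0}\frac{|g(p,i)|}{Z(p)^2},\qquad A=b\eta^{-3}+\sqrt\eta\,\Lambda.$$
By Lemma 2.1, $g$ is bounded, so $\Lambda<\infty$. We shall prove that $\Lambda\le CA$.

### 4.1 Large parts

**Lemma 4.2.** *If $p\in\Omega_f$, $z\ge Z(p)$ and $p_i\ge1/z$, then $|g(p,i)|\le CAz^2$.*

**Proof.** Differentiating (4.3) and using (2.4) gives
$$(\lambda-\tilde L)g=\lambda\,\partial f+h_u.$$
The right side is bounded by $9b$. Take the marks of Proposition 3.1 and $T=z^2\eta^{-3}$. Dynkin's formula, applied to each mark, gives
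$$\big|g(p,i)-e^{-\lambda T}E\,g(p(T),I(T))\big|\le9bT,$$
$$\Big|\sum_jp_jg(p,j)-e^{-\lambda T}E\,g(p(T),J(T))\Big|\le9bT.$$
The sum over $j$ vanishes by (2.3), and $I(T)=J(T)$ on $\{\tau\le T\}$. Therefore
$$|g(p,i)|\le18bT+2\Lambda\,E\big[Z(p(T))^2;\ \tau>T\big].$$
By the Cauchy–Schwarz inequality, Lemma 2.4(a) and Proposition 3.1, the last expectation is at most $C\sqrt\eta\,z^2$. $\square$

### 4.2 Small parts

**Lemma 4.3.** *If $p\in\Omega_f$ and $0<p_i<1/Z(p)$, then $|g(p,i)|\le CAZ(p)^2$.*

**Proof.** For $q\in\Omega_f$ and $0<y\le2/z_0$, let $(q,y)$ be the vector $q$ with a part $y$ appended. It has total mass $1+y$. Let $q+ye_j$ be the vector $q$ with $y$ added to its $j$th part. Define the following functions of $q\in\Omega_f$:
$$v_y(q)=u(q,y),\qquad f_y(q)=f(q,y),$$
$$B_y(q)=\sum_jq_j\,u(q+ye_j),\qquad G_y(q)=E\,u\big(q,Uy,(1-U)y\big).$$
All four are bounded by $1$ and have bounded derivatives in $y$. Below, $Z$ stands for $Z(q)$. By (2.3) and Lemma 2.4(b),
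$$|\partial_yf_y|\le1,\qquad|\partial_yv_y|\le16\Lambda Z^2,\qquad|\partial_yG_y|\le16\Lambda Z^2.\tag{4.4}$$
We establish three better estimates in turn:
$$|\partial_yB_y|\le CAZ^2,\tag{4.5}$$
$$|B_y-v_y|\le CAyZ^2,\tag{4.6}$$
$$|\partial_yv_y|\le CAZ^2.\tag{4.7}$$

**Proof of (4.5).** We have
$$\partial_yB_y(q)=\frac1{1+y}\sum_jq_j\,g(q^{j},j),\qquad q^{j}=\frac{q+ye_j}{1+y},$$
where $j$ still labels the enlarged part. Lemma 2.4(b) gives $Z(q^j)\le4Z$.

Suppose $q_j\ge1/Z$. The enlarged part of $q^j$ has size $(q_j+y)/(1+y)\ge q_j$, so Lemma 4.2 applies with $z=4Z$. It gives $|g(q^j,j)|\le CAZ^2$.

The remaining indices have total weight at most $6\eta$, by (2.5) and (2.8). For these, $|g(q^j,j)|\le16\Lambda Z^2$. Since $\eta\Lambda\le A$, (4.5) follows.

**Proof of (4.6).** Evaluate (1.1) at the vector $(q,y)$, and separate the moves that involve the appended part. This gives
$$(1+y)^2(Lu)(q,y)=Lv_y(q)+2y\,(B_y-v_y)(q)+\theta y^2(G_y-v_y)(q).$$
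By (4.3), the left side equals $\lambda(1+y)^2(v_y-f_y)(q)$. With $\kappa=\lambda+2y$, we obtain
$$(\kappa-L)v_y=\lambda f_y+2yB_y+\mathcal E_y,\tag{4.8}$$
where
$$\mathcal E_y=\lambda(2y+y^2)(f_y-v_y)+\theta y^2(G_y-v_y).$$
Note that $|\mathcal E_y|\le Cb\kappa y$.

Any bounded measurable $\varphi$ on $\Omega_f$ satisfies $\varphi=\int_0^\infty e^{-\kappa t}P_t(\kappa-L)\varphi\,dt$. Hence Lemma 2.4(a) gives, for $c>0$,
$$|(\kappa-L)\varphi|\le c\,\kappa Z^2\ \text{ on }\Omega_f\quad\Longrightarrow\quad|\varphi|\le Cc\,Z^2\ \text{ on }\Omega_f.\tag{4.9}$$

Subtracting $(\kappa-L)u=\lambda f+2yu$ from (4.8) yields
$$(\kappa-L)(v_y-u)=\lambda(f_y-f)+2y(B_y-u)+\mathcal E_y.$$
As $y\downarrow0$, we have $f_y\to f$ and $B_y\to u$. So (4.4) and (4.5) give $|f_y-f|\le y$ and $|B_y-u|\le CAyZ^2$. The right side of the last display is therefore at most $CAy\kappa Z^2$ in absolute value. By (4.9), $|v_y-u|\le CAyZ^2$. Combining this with the bound on $B_y-u$ proves (4.6).

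**Proof of (4.7).** The operator $L$ in (4.8) acts on $q$ alone and has bounded rates, so it commutes with $\partial_y$. Differentiating (4.8), and recalling that $\partial_y\kappa=2$, we find
$$(\kappa-L)\,\partial_yv_y=\lambda\,\partial_yf_y+2(B_y-v_y)+2y\,\partial_yB_y+\partial_y\mathcal E_y.$$
By (4.4)–(4.6), the first three terms on the right are bounded by $CA\kappa Z^2$. For the fourth, (4.4) gives
$$|\partial_y\mathcal E_y|\le Cb\kappa\,(1+y\Lambda Z^2)\le CA\kappa Z^2,$$
because $by\le2b/z_0\le\eta$. Now (4.7) follows from (4.9).

To finish, let $p$ and $i$ be as in the lemma. Let $q$ be obtained from $p$ by deleting $p_i$ and normalizing, and put $y=p_i/(1-p_i)\le2/z_0$. Up to order, $(q,y)=(1+y)p$. By (2.3), $g(p,i)=(1+y)\,\partial_yv_y(q)$. The lemma follows from (4.7) and Lemma 2.4(c). $\square$

### 4.3 Proof of Theorem 4.1

Lemma 4.2 with $z=Z(p)$ and Lemma 4.3 together cover every part of every $p\in\Omega_f$. Hence
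$$\Lambda\le C_*\big(b\eta^{-3}+\sqrt\eta\,\Lambda\big)$$
for an absolute constant $C_*$ that does not depend on $\eta$. Fix $\eta\le1/24$ with $C_*\sqrt\eta\le1/2$. Since $\Lambda$ is finite, $\Lambda\le2C_*\eta^{-3}b$. This is (4.1).

Let $p\in\Omega_f$ with $p_1\ge1-\eta/4$. By Lemma 2.4(d), $Z=z_0$ along the segment from $s$ to $p$. That segment has $\ell^1$ length $2(1-p_1)$, so integrating (4.1) gives (4.2).

For general $p$, merge all parts after the $k$th into the first part and let $k\to\infty$. Continuity of $R_\lambda f$ gives (4.2) again. $\square$

## 5 Proof of uniqueness and convergence

We now prove Theorem 1.1. Throughout this section, $f\in\mathcal A$ is scaled so that $\|f\|_\infty\le1$ and $\|\partial f\|\le1$.

**Proof of (a).** By Corollary 2.3, the Cesàro means of $\mu K^n$ are tight. Their limit points are invariant, because $K$ preserves bounded continuous functions. This proves existence.

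For uniqueness, choose $\lambda_k\downarrow0$ such that $R_{\lambda_k}f(s)$ converges, say to $c$. We show that $\int f\,d\nu=c$ for every invariant probability measure $\nu$. This suffices, since $\mathcal A$ determines measures.

By (2.1) and the mean ergodic theorem, $R_{\lambda_k}f$ converges in $L^2(\nu)$ to a function $f^*$ with $Kf^*=f^*$ and $\int f^*d\nu=\int f\,d\nu$. By stationarity,
$$E_\nu\big[(f^*(\xi(n))-f^*(\xi(0)))^2\big]=2\int f^*\,(f^*-K^nf^*)\,d\nu=0.$$
So $f^*$ is almost surely constant along the stationary chain.

Let $0<\delta\le\eta/4$. By (4.2), $|f^*-c|\le C_1\delta$ holds $\nu$-almost everywhere on $\{p_1>1-\delta\}$. From every $p\in\Omega_1$ the chain reaches this set with positive probability, by merging finitely many of its largest parts. Since $f^*$ is constant along the chain, $|f^*(p)-c|\le C_1\delta$ for $\nu$-almost every $p$. Letting $\delta\downarrow0$ gives $\int f\,d\nu=c$.

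**Proof of (b).** The Cesàro means are tight and all their limit points are invariant, so they converge to $\pi$.

The total variation distance between $\mu P_tK$ and $\mu P_t$ is at most that between $N+1$ and $N$, where $N$ is Poisson with mean $t/\beta_m$. This tends to $0$. Hence every limit point of the tight family $(\mu P_t)$ as $t\to\infty$ is invariant, and so equals $\pi$.

**Proof of (c): sufficiency.** Assume (1.2), and put $f_k=K^kf$. It is enough to show that
$$d_n:=\int(f_n-f_{n-1})\,d\mu\longrightarrow0.\tag{5.1}$$
Indeed, every limit point of the tight sequence $(\mu K^n)$ is then invariant.

Fix $\varepsilon>0$ and $n\ge2$. Under $P_\mu$, both
$$Y_j=f_{n-j}(\xi(j))\quad(0\le j\le n),\qquad D_j=(f_{n-j}-f_{n-j-1})(\xi(j))\quad(0\le j<n)$$
are martingales. They satisfy $|Y_j|\le1$, $|D_j|\le2$ and $ED_j=d_n$. Orthogonality of increments gives
$$\sum_jE(Y_{j+1}-Y_j)^2\le1,\qquad\sum_jE(D_{j+1}-D_j)^2\le4.\tag{5.2}$$

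Put $\varepsilon_k=\varepsilon/(18bk)$. Call the step from time $j$ to $j+1$ *short* if it leaves the state unchanged or is a split with $U\le\varepsilon_{n-j}$. Its conditional probability given the past is
$$\gamma_j=(1-\beta_m)\big(1-|\xi(j)|_2^2\big)+\big(1-\beta_s+\beta_s\sigma((0,\varepsilon_{n-j}])\big)\,|\xi(j)|_2^2,$$
where $|p|_2^2=\sum_ip_i^2$.

A short step moves the state by at most $2\varepsilon_{n-j}$. By Lemma 2.1, $f_{n-j-1}$ is $9b(n-j)$-Lipschitz. So on a short step,
$$|Y_{j+1}-Y_j|\ge\Delta_j:=(|D_j|-\varepsilon)_+.$$
By (5.2), $\sum_{j<n}E[\gamma_j\Delta_j^2]\le1$. Since $\Delta_j^2\le2\Delta_{j+1}^2+2(D_{j+1}-D_j)^2$, it follows that
$$\sum_{j=0}^{n-2}E[\gamma_{j+1}\Delta_j^2]\le10.\tag{5.3}$$

From a state $p$, the largest part is split with probability $\beta_sp_1^2$. The new state $p'$ then satisfies $|p'|_2^2\ge p_1^2/4$ and $1-|p'|_2^2\ge Up_1^2$. Hence there is $c'=c'(\sigma,\beta_s)>0$ such that
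$$E[\gamma_{j+1}\mid\xi(0),\dots,\xi(j)]\ge c'\,\xi_1(j)^4\,a_{n-j-1},$$
where
$$a_k=2-\beta_m-\beta_s+\sigma((0,\varepsilon_k]).$$
We have $\sum_{k\ge1}\sigma((0,\varepsilon_k])=E\lfloor\varepsilon_1/U\rfloor$. So (1.2) implies $\sum_ka_k=\infty$.

By tightness there is $\delta>0$ with $P_\mu[\xi_1(j)<\delta]\le\varepsilon/2$ for all $j$. Then $E[\Delta_j;\,\xi_1(j)\ge\delta]\ge|d_n|-2\varepsilon$. Jensen's inequality and (5.3) now give
$$c'\delta^4\,(|d_n|-2\varepsilon)_+^2\sum_{k=1}^{n-1}a_k\le10.$$
Thus $\limsup_n|d_n|\le2\varepsilon$, which proves (5.1).

**Proof of (c): necessity.** Suppose that $\beta_m=\beta_s=1$ and $\int x^{-1}\sigma(dx)<\infty$. When this integral is finite, every invariant probability measure gives positive mass to $\{s\}$, by [10, Theorem 8].

By (a), the stationary chain is ergodic. Since $s$ is an atom of $\pi$, the Cesàro means of $P_s[\xi(n)=s]$ converge to $\pi(\{s\})$. The number of parts changes by exactly one at each step, so these probabilities vanish for odd $n$. Hence
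$$\limsup_nP_s[\xi(n)=s]\ge2\pi(\{s\})>\pi(\{s\}).$$
Since $\{s\}$ is closed, this rules out weak convergence to $\pi$. $\square$

Corollary 1.2 follows, because $PD(\theta)$ is invariant and the uniform law satisfies (1.2).

## 6 Appendix

**Proof of Proposition 2.2.** Split the generators into their merging and splitting terms: $L=L_m+L_s$ and $\tilde L=\tilde L_m+\tilde L_s$. Put
$$r(w)=-\frac{\psi'(w)}{100}=b\Big(\frac1{(1+w)^2}+E\frac U{(1+wU)^2}\Big).$$
We use the elementary inequality $x^2e^{-cx}\le2(1+c)^{-2}$, valid for $0\le x\le1$ and $c\ge0$.

Fix $w\ge z$. Write $F=F(p,w)$ and $F'=\partial_wF(p,w)=-\sum_ip_i^2e^{-wp_i}$. For a marked partition $(p,i)$ write $X=p_i$. Then
$$\begin{aligned}\tilde L_me^{-wX}&=-2Xe^{-wX}\sum_{j\ne i}p_j(1-e^{-wp_j})\\&\le-2(1-F)Xe^{-wX}+2X^2e^{-wX}\\&\le-2(1-F)Xe^{-wX}+8r(w).\end{aligned}\tag{6.1}$$
Since $1-U\ge1/2$, we also have
$$\tilde L_se^{-wX}\le\theta X^2\big(E[Ue^{-wUX}]+e^{-wX/2}\big)\le8r(w).\tag{6.2}$$
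Averaging over a size-biased mark by (2.2) gives
$$L_mF\le2(1-F)F'+8r(w),\qquad L_sF\le8r(w).$$

The function $x\mapsto xe^{-wx}$ is subadditive and is bounded by $1/(ew)$. So a merger changes $zF$ by an amount in $[-1,0]$, and a split changes it by an amount in $[0,1]$. On these two intervals, $e^x-1\le x/2$ and $e^x-1\le2x$ respectively. Therefore
$$Le^{zF}\le ze^{zF}\big(\tfrac12L_mF+2L_sF\big)\le ze^{zF}\big((1-F)F'+20r(w)\big).\tag{6.3}$$

Let $\delta=\beta_m/2\le1/2$, and suppose that $F(p,w+\delta)\le1/4$. We need three observations.

- Since all parts are at most $1$, we have $F\le e^\delta/4\le1/2$.
- By convexity in $w$, we have $F+\delta F'\le F(p,w+\delta)$.
- Since $r(w+\delta)\ge(1+\delta)^{-2}r(w)$, we have $20\beta_mr(w)\le\psi(w)-\psi(w+\delta)$.

Write $\Phi(p,w)=F(p,w)-\psi(w)$. Recall that $K=I+\beta_mL$ and $\tilde K=I+\beta_m\tilde L$. Combining the observations with (6.1)–(6.3) and $1+x\le e^x$, we obtain
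$$Ke^{z\Phi(\cdot,w)}(p)\le e^{z\Phi(p,w+\delta)},\tag{6.4}$$
$$\tilde K\big(e^{-wX}-\psi(w)\big)\le e^{-(w+\delta)X}-\psi(w+\delta).\tag{6.5}$$

Now fix $n$ and start the chain at $p$. Put $w_k=z+(n-k)\delta$ for $0\le k\le n$. Let $\rho$ be the first $k\le n$ with $F(\xi(k),w_k)>1/4$, and let $\rho=\infty$ if there is none. By (6.4) and (6.5), the processes
$$e^{z\Phi(\xi(k),w_k)}\qquad\text{and}\qquad e^{-w_kX(k)}-\psi(w_k),$$
stopped at $\rho$, are supermartingales.

On $\{\rho\le n\}$, the hypothesis of the proposition gives
$$\Phi(\xi(\rho),w_\rho)>\tfrac14-\psi(z)\ge F(p,z)+a\ge\Phi(p,w_0)+a.$$
Markov's inequality for the first supermartingale at time $n\wedge\rho$ therefore yields
$$P\big[\rho\le n\ \text{ or }\ \Phi(\xi(n),z)\ge\Phi(p,w_0)+a\big]\le e^{-az}.\tag{6.6}$$
Since $\Phi(p,w_0)\le H(p,z)$, this proves (2.6).

For the second supermartingale, use $0\le\psi(w_k)\le\psi(z)$ and $w_0\ge z$ to get
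$$E\big[e^{-zX(n)};\ \rho>n\big]\le e^{-zp_i}+\psi(z).$$
Adding the bound $P[\rho\le n]\le e^{-az}$ from (6.6) proves (2.7). $\square$
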